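\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\O{\mathcal{O}}
\def\B{\mathcal{B}}
\def\Q{\mathcal{Q}}
\def\F{\mathcal{F}}
\def\K{\mathcal{K}}
\def\L{\mathcal{L}}
\def\Z{\mathcal{Z}}
\def\C{\mathbb{C}}
\def\p{\mathbb{P}}
\def\g{\mathfrak{g}}
\def\Ext{\mathrm{Ext}}
\def\ext{\mathrm{ext}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\Gr{\mathrm{Gr}}
\def\PGL{\mathrm{PGL}}
\def\Sym{\mathrm{Sym}}
\def\rk{\mathrm{rk}}
\newcommand{\wt}{\widetilde}
\numberwithin{equation}{section}

\title{K3 Surfaces of Genus 32 and Nets of Quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
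\begin{document}

\begin{abstract}
We show that a general polarized K3 surface of genus $32$ parametrizes the rational normal quintics in $\p^5$ which are apolar to a net of quadrics, and that the surface determines the net. Hence the moduli spaces of K3 surfaces of genus $32$ and of genus $5$ are birational. We deduce that the moduli space in genus $32$ is stably rational and that the universal K3 surface over it is rational. The net comes from rigid vector bundles on the surface, and the surface is recovered as a zero locus in a moduli space of Kronecker modules.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the $19$-dimensional moduli space $\F_g$ of primitively polarized K3 surfaces of genus $g$ (degree $2g-2$) and the universal surface $\F_{g,1}$ over it. It is a long-standing problem to describe the general member of $\F_g$ explicitly and to determine the birational type of $\F_g$. We give such a description for $g=32$.

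Mukai described the general member for $g\leqslant 13$ and $g=16,18,20$ \cite{mu10,mufano,mu11,mu13,mu16,mu18}, mostly as the zero locus of a section of a vector bundle on a fixed variety. Recent models of this kind lie in quiver moduli spaces \cite{meng,quiv}, and include the case $g=21$ \cite{meng}. Using cubic fourfolds, Farkas and Verra proved that $\F_{14,1}$ is rational \cite{fv14} and that $\F_{22,1}$ is unirational \cite{fv22}. The unirationality of $\F_{33}$ is asserted in the preprint \cite{kar}. On the other hand, $\F_g$ is of general type for $g>62$ and has non-negative Kodaira dimension for most $g\geqslant 41$ \cite{ghs}. We know of no result in the literature on the stable rationality of $\F_g$, or on the rationality of $\F_{g,1}$, with $g>22$.

Let $V$ be a vector space of dimension $6$. A \textit{net} is a $3$-dimensional subspace $N\subset\Sym^2V$. A curve $C\subset\p(V)$ is \textit{apolar} to $N$ if every quadric $q\in\Sym^2V^*$ containing $C$ is annihilated by $N$. In dimension $4$, the twisted cubics apolar to a general net form a Fano threefold of genus $12$ \cite{mufano}. In dimension $6$, the rational normal quintics form a family of dimension $32$ and each lies on $10$ independent quadrics, so one expects a surface. We compactify the family of quintics by a moduli space $\K$ of Kronecker modules, as was done for twisted cubics in \cite{eps}. The apolarity condition then defines a closed subscheme $Z(N)\subset\K$ (Definition \ref{ZN}).

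\begin{thm}\label{main}
(i) For a general net $N$, the scheme $Z(N)$ is a K3 surface of genus $32$, and the rational normal quintics apolar to $N$ form a dense open subset of it. Every K3 surface whose Picard group is generated by a class of degree $62$ is of the form $Z(N)$ for some net $N$.

(ii) The assignment $N\mapsto Z(N)$ induces a birational map
\[\Gr(3,\Sym^2V)/\PGL(V)\dashrightarrow\F_{32}.\]
In particular, $\F_{32}$ is birational to $\F_5$.

(iii) The moduli space $\F_{32}$ is stably rational.

(iv) The universal K3 surface $\F_{32,1}$ is rational.
\end{thm}

Hassett's divisor $\mathcal{C}_{62}$ in the moduli space of cubic fourfolds is birational to $\F_{32}$ \cite[\S5]{has}. Thus it is also birational to $\F_5$ and stably rational. We do not decide whether $\F_{32}$ is rational. By (ii), this is equivalent to the same question for intersections of three quadrics in $\p^5$.

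The proof starts from a K3 surface $S$ of genus $32$ and Picard rank one. As in Mukai's work, we use stable bundles which are determined by their Mukai vectors. In section \ref{bundles}, bundles $B$ and $Q$ of ranks $2$ and $5$ give the space $V=\Hom(B,Q)$, a net $N\subset\Sym^2V$ and a morphism $S\to Z(N)$.

Section \ref{resolution} constructs the first three terms of a resolution of each skyscraper sheaf by rigid bundles. In section \ref{moduli}, this resolution identifies $S$ with a connected component of $Z(N)$. We then show that this component contains every degenerate Kronecker module in $Z(N)$. Since the space of smooth quintics is affine, there is no other component. Neither a cohomology computation on $\K$ nor a computer is needed.

In section \ref{families} we let the net vary and prove Theorem \ref{main}. Part (iv) reduces to the rationality of the moduli space of nets of binary forms of degree $10$, which is proved in the appendix. Section \ref{preliminaries} collects the facts on Kronecker modules and stable sheaves that we use.

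\subsection*{Notations}
We work over $\C$, and $\p(W)$ is the space of lines in $W$. Write $\hom$ and $\ext^i$ for the dimensions of $\Hom$ and $\Ext^i$. A sheaf is \textit{stable} if it is torsion free and slope stable, and $\mu_{\max},\mu_{\min}$ are the extreme Harder--Narasimhan slopes. A quotient $Y/G$ means a variety with function field $\C(Y)^G$. We regard $t\in\Sym^2V\subset V\otimes V$ as a symmetric bilinear form on $V^*$, and write $tx\in V$ for its contraction with $x\in V^*$. For $X\subset V^*$, the span of all $tx$ with $t\in N$ and $x\in X$ is denoted by $NX$.

\section{Preliminaries}\label{preliminaries}
\subsection{Kronecker Modules}
A \textit{Kronecker module} will mean a linear map $m:V\otimes B_0\to Q_0$ with $\dim B_0=2$ and $\dim Q_0=5$. After choosing bases, it is a $2\times5$ matrix $(x_{ij})$ with entries in $V^*$. It is \textit{stable} if $m$ is surjective and $\dim m(V\otimes b)\geqslant3$ for all nonzero $b\in B_0$. Equivalently, the columns are independent and, in any basis, each row spans a subspace of $V^*$ of dimension at least $3$.

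Since $2$ and $5$ are coprime, stable modules have a smooth projective fine moduli space $\K$ of dimension $6\cdot2\cdot5-2^2-5^2+1=32$ \cite{king}. The universal module $V\otimes\B\to\Q$ is defined up to a twist by a line bundle. We fix the twist by requiring $\det\Q\cong(\det\B)^3$, and set $\L=\det\B$.

Call $m$ \textit{nondegenerate} if $m(V\otimes b)=Q_0$ for all $b\neq0$. Thus $m$ is degenerate if and only if, in suitable bases, its matrix has a column $\binom{x}{0}$. Let $\K^\circ\subset\K$ be the open set of nondegenerate modules.

\begin{lemma}\label{affine}
$\K^\circ\cong\PGL(V)/\PGL_2$ is the space of rational normal quintics in $\p(V)$. It is affine.
\end{lemma}
\begin{proof}
A nondegenerate module is a pencil of $5\times6$ matrices of constant rank $5$. By Kronecker's classification of pencils, it has the form
\[\begin{pmatrix}z_0&z_1&z_2&z_3&z_4\\ z_1&z_2&z_3&z_4&z_5\end{pmatrix}\]
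for a basis $z_0,\dots,z_5$ of $V^*$. The ten $2\times2$ minors are a basis of the quadrics containing a rational normal quintic. The stabilizer in $\PGL(V)$ of the module, and of the curve, is $\PGL_2$. A quotient of an affine group by a reductive subgroup is affine.
\end{proof}

For $\psi\in V$ let $m_\psi=m(\psi\otimes-):B_0\to Q_0$. Put $A_0=Q_0^*\otimes\det B_0$ and let
\[\psi^\dagger:A_0\to B_0^*\otimes\det B_0\cong B_0\]
be the transpose of $m_\psi$. The isomorphism on the right is skew-symmetric. Hence the map
\begin{equation}\label{mult}
V\otimes V\to\Hom(A_0,Q_0)=Q_0\otimes Q_0\otimes\det B_0^*,\qquad \psi\otimes\psi'\mapsto m_\psi\circ\psi'^\dagger
\end{equation}
sends $\Sym^2V$ to $\bigwedge^2Q_0\otimes\det B_0^*$. These constructions make sense for families of modules.

\begin{defn}\label{ZN}
For a net $N$, let $Z(N)\subset\K$ be the zero scheme of the section of the rank $30$ bundle $N^*\otimes\bigwedge^2\Q\otimes\L^{-1}$ given by (\ref{mult}). In terms of matrices, its equations are
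\begin{equation}\label{eqs}
t(x_{1i},x_{2j})=t(x_{1j},x_{2i}),\qquad t\in N,\quad 1\leqslant i<j\leqslant5.
\end{equation}
\end{defn}
Thus $Z(N)\cap\K^\circ$ consists of the quintics apolar to $N$, and every irreducible component of $Z(N)$ has dimension at least $2$.

\subsection{Stable Sheaves on K3 Surfaces}
From here to the end of section \ref{moduli}, $S$ is a K3 surface with $\mathrm{Pic}(S)=\mathbb{Z}H$, where $H$ is ample and $H^2=62$. Write $v(G)=(r,k,s)$ if $G$ has rank $r$, $c_1(G)=kH$ and $\chi(G)=r+s$. Then $\mu(G)=k/r$ and
\[\chi(G,G')=rs'+r's-62kk'.\]
We use the following standard facts; see \cite{mubundles} and \cite[Chapters 9, 10]{huy}.
\begin{enumerate}
\item[(a)] A stable sheaf satisfies $\chi(G,G)\leqslant2$, that is, $rs\leqslant31k^2+1$.
\item[(b)] If $r>0$ and $rs=31k^2+1$, there is a unique stable sheaf with Mukai vector $(r,k,s)$, and it is locally free \cite{kul,mubundles}. We call it a \textit{rigid bundle}.
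\item[(c)] Let $T$ be a stable bundle and $G$ a stable sheaf of the same slope. A nonzero map $T\to G$ is an isomorphism, and a nonzero map $G\to T$ identifies $G^{**}$ with $T$.
\item[(d)] On a K3 surface of Picard rank one, a simple vector bundle with primitive isotropic Mukai vector is Gieseker stable \cite[Proposition 3.14]{mubundles}.
\end{enumerate}
For a rigid bundle $T$ with $v(T)=(\rho,u,s_T)$, define the additive functions
\[d_T(G)=\rho k-ur,\qquad\varepsilon_T(G)=\rho\,\chi(T,G)-r.\]
Thus $\mu(G)-\mu(T)=d_T(G)/\rho r$. Using $\rho s_T=31u^2+1$, one finds $r\varepsilon_T(G)=31d_T(G)^2-\rho^2(31k^2-rs)$. Hence (a) gives
\begin{equation}\label{eps}
\varepsilon_T(G)\leqslant\frac{31d_T(G)^2+\rho^2}{\rk\,G}\qquad\text{for $G$ stable.}
\end{equation}
The next two lemmas are variants of arguments of Mukai and Yoshioka \cite{mubundles,yos}.

\begin{lemma}\label{subquot}
Let $T$ be a rigid bundle.

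(i) A torsion free quotient $I$ of $T^{\oplus n}$ is of the form $T^{\oplus i}\oplus I'$, where $I'=0$ or $\mu_{\min}(I')>\mu(T)$.

(ii) A saturated subsheaf $G\subset T^{\oplus n}$ with $d_T(G)=-1$ and $\Hom(T,G)=0$ is stable.
\end{lemma}
\begin{proof}
(i) We have $\mu_{\min}(I)\geqslant\mu(T)$. If $I$ has a stable quotient of slope $\mu(T)$, then one of the $n$ copies of $T$ maps isomorphically to it by (c). So $T$ splits off, and we repeat the argument.

(ii) The sheaf $G$ is reflexive. If it had a nonzero subsheaf with $d_T\geqslant0$, it would contain a stable sheaf of slope $\mu(T)$, and hence a copy of $T$ by (c). So all nonzero subsheaves have $d_T\leqslant-1$, and those of smaller rank have smaller slope.
\end{proof}

\begin{lemma}\label{bn}
Let $T$ be a rigid bundle of rank $\rho$. Let $G\neq0$ be torsion free of rank $r$ with $\mu_{\min}(G)>\mu(T)$. Put $j=\ext^1(T,G)=\hom(T,G)-\chi(T,G)$ and form the universal extension
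\[0\to T\otimes\Ext^1(G,T)^*\to\wt{G}\to G\to0.\]
Let $G_1,\dots,G_n$ be the stable factors of a refinement of the Harder--Narasimhan filtration of $\wt{G}$. Then $\mu(T)<\mu(G_i)\leqslant\mu_{\max}(G)$ and
\[\sum d_T(G_i)=d_T(G),\qquad\sum\rk\,G_i=r+\rho j,\qquad\sum\varepsilon_T(G_i)=\rho\hom(T,G)-r.\]
In particular, if $G$ is stable and $d_T(G)=1$, then
\begin{equation}\label{done}
(r+\rho j)\bigl(\rho\hom(T,G)-r\bigr)\leqslant31+\rho^2.
\end{equation}
\end{lemma}
\begin{proof}
We have $\Ext^2(T,G)=\Hom(G,T)^*=0$, which gives the formula for $j$, and $\ext^1(G,T)=j$ by Serre duality. The slopes of $\wt{G}$ lie between $\mu(T)$ and $\mu_{\max}(G)$. A stable quotient of $\wt{G}$ of slope $\mu(T)$ would receive a nonzero map from $T^{\oplus j}$, so it would be $T$ by (c). But $\Hom(\wt{G},T)=0$ since the extension is universal. The three identities follow from additivity, as $d_T(T)=0$ and $\varepsilon_T(T)=\rho$. If $d_T(G)=1$, there is only one factor and (\ref{eps}) applies to it.
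\end{proof}

\section{Rigid Bundles and the Net of Quadrics}\label{bundles}
Let $A,E,B,Q$ be the rigid bundles with
\[v(A)=(5,2,25),\quad v(E)=(7,3,40),\quad v(B)=(2,1,16),\quad v(Q)=(5,3,56).\]
Their slopes increase in this order. By uniqueness, $A\cong Q^*\otimes\det B$, and we fix such an isomorphism.

\begin{lemma}\label{homs}
For $(T,G)=(A,E),(A,B),(E,B),(B,Q)$, the space $\Hom(T,G)$ has dimension $3,6,6,6$ respectively, and $\Ext^i(T,G)=0$ for $i>0$.
\end{lemma}
\begin{proof}
The numbers are the values of $\chi(T,G)$, and $d_T(G)=1$ in each case. The inequality (\ref{done}) reads
\begin{align*}
(7+5j)(8+5j)&\leqslant56,&(2+5j)(28+5j)&\leqslant56,\\
(2+7j)(40+7j)&\leqslant80,&(5+2j)(7+2j)&\leqslant35
\end{align*}
respectively. So $j=0$. The groups $\Ext^2$ vanish by stability.
\end{proof}

Set $V=\Hom(B,Q)$ and let $m:V\otimes B\to Q$ be the evaluation map. Transposition $\psi\mapsto\psi^\dagger$ identifies $V$ with $\Hom(A,B)$.

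\begin{prop}\label{seq}
There is an exact sequence
\begin{equation}\label{EBQ}
0\to E\to V\otimes B\overset{m}{\longrightarrow}Q\to0.
\end{equation}
It identifies $\Hom(E,B)$ with $V^*$ and $\Hom(A,E)$ with a net $N=N(S)\subset\Sym^2V$. The composition of $t\in N$ and $x\in V^*$ is $tx\in V=\Hom(A,B)$.
\end{prop}
\begin{proof}
Let $I\subset Q$ be the image of $m$, so that $\hom(B,I)=6$. If $d_B(I)=0$, then $I\cong B^{\oplus i}$ by Lemma \ref{subquot}(i), with $i\leqslant2$, which is impossible. So $d_B(I)\geqslant1$. As $Q$ is stable with $d_B(Q)=1$, the subsheaf $I$ has finite colength $c$. Then $\chi(B,I)=6-2c$, so $j=2c$ and (\ref{done}) gives $7(5+4c)\leqslant35$. Hence $m$ is surjective.

The kernel has Mukai vector $(7,3,40)$ and is stable by Lemma \ref{subquot}(ii), so it is $E$. Applying $\Hom(-,B)$ gives an injection $V^*\to\Hom(E,B)$, which is bijective by Lemma \ref{homs}.

Applying $\Hom(A,-)$ shows that $\Ext^i(A,Q)=0$ for $i>0$, and that $\Hom(A,E)$ is the kernel of the map $V\otimes V\to\Hom(A,Q)$ given by (\ref{mult}). This map sends $\Sym^2V$ to the sections of the direct summand $(\bigwedge^2Q)(-H)$ of $A^*\otimes Q$. Since $\mathrm{ch}_2(Q)=51$, we have
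\[\mathrm{ch}\bigl(\textstyle\bigwedge^2Q\bigr)=(10,12H,432),\qquad\mathrm{ch}\bigl((\textstyle\bigwedge^2Q)(-H)\bigr)=(10,2H,-2).\]
So the summand has $h^0=\chi=18$. As $\dim\Sym^2V=21$, the kernel meets $\Sym^2V$ in dimension at least $3$, and is therefore contained in it. The last assertion is clear from the construction.
\end{proof}

For $p\in S$ and a nonzero $b\in B_p$, let $B_b=\ker(B\to B_p/\C b)$. It is stable and $v(B_b)=(2,1,15)$.

\begin{lemma}\label{Bb}
We have $\hom(A,B_b)\leqslant2$, $\chi(E,B_b)=-1$ and $\hom(E,B_b)\leqslant1$.
\end{lemma}
\begin{proof}
We have $\chi(A,B_b)=6-5=1$ and $\chi(E,B_b)=6-7=-1$. For $T=A$, inequality (\ref{done}) is $(2+5j)(3+5j)\leqslant56$, so $j\leqslant1$. For $T=E$, it is $(2+7j)(7j-9)\leqslant80$, so $j\leqslant2$.
\end{proof}

\begin{cor}\label{morphism}
For every $p\in S$ the Kronecker module $m_p:V\otimes B_p\to Q_p$ is stable. The family $m$ defines a morphism $\iota:S\to Z(N)$ with $\iota^*\B\cong B$ and $\iota^*\Q\cong Q$.
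\end{cor}
\begin{proof}
The map $m_p$ is surjective. An element $\psi\in V$ kills $b\in B_p$ if and only if $\psi^\dagger:A\to B$ factors through $B_b$. So $\dim m_p(V\otimes b)\geqslant4$ by Lemma \ref{Bb}. The morphism to $\K$ factors through $Z(N)$ by the definition of $N$. The last assertion holds because $\det Q\cong(\det B)^3$.
\end{proof}

The following lemma will control the degenerate modules in $Z(N)$.

\begin{lemma}\label{NX}
(i) For $0\neq x\in V^*$ we have $\dim Nx\geqslant2$. Equality holds if and only if $x:E\to B$ is not surjective, and then its cokernel is $\O_p$ for a point $p\in S$.

(ii) For a $2$-dimensional subspace $X\subset V^*$ we have $\dim NX\geqslant4$.
\end{lemma}
\begin{proof}
Let $X\subset V^*$ have dimension $i\in\{1,2\}$ and let $G$ be the kernel of $X\otimes E\to B$. The image has rank at most $2$ and slope in $[3/7,1/2]$. So it has finite colength $c$ in $B$. Then $d_E(G)=-1$, and $G$ is stable by Lemma \ref{subquot}(ii). Moreover,
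\[\Hom(A,G)=\ker(X\otimes N\to V).\]

If $i=1$, then $v(G)=(5,2,24+c)$, so $c\leqslant1$ by (a). By (b) and (c), $\Hom(A,G)\neq0$ if and only if $G\cong A$, if and only if $c=1$. In that case $\hom(A,G)=1$.

If $i=2$, then $v(G)=(12,5,64+c)$, so $c=0$ by (a). Hence $\chi(A,G)=0$ and $d_A(G)=1$. With $j=\hom(A,G)$, inequality (\ref{done}) is $(5j+12)(5j-12)\leqslant56$. So $j\leqslant2$.
\end{proof}

\section{Resolution of a Point}\label{resolution}
Fix $p\in S$ and let $K_1$ be the kernel of the evaluation map $B\otimes B_p^*\to\O_p$. It is slope semistable with $v(K_1)=(4,2,31)$.

The maps $\Hom(T,B)\otimes B_p^*\to\Hom(T,\O_p)=T_p^*$ are surjective for $T=E$ and $T=A$. Indeed, the first is dual to the inclusion $E_p\subset V\otimes B_p$, and the second is $m_p$ up to a twist. Together with Lemma \ref{homs}, this gives
\begin{equation}\label{K1}
\hom(E,K_1)=5,\qquad\Ext^i(E,K_1)=\Ext^i(A,K_1)=0\quad(i>0).
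\end{equation}

\begin{lemma}\label{step1}
The evaluation map $E\otimes\Hom(E,K_1)\to K_1$ is surjective. Its kernel $K_2$ is a stable bundle with $v(K_2)=(31,13,169)$.
\end{lemma}
\begin{proof}
We first note that a subsheaf $G\subset K_1$ of rank $2$ and slope $1/2$ is contained in a copy of some $B_b$. Indeed, $G$ is stable and $G^{**}\cong B$ by (c). So $G\subset B\otimes\beta$ for some nonzero $\beta\in B_p^*$, and we take $b\in\ker\beta$.

Let $I$ be the image of the evaluation map, so that $\hom(E,I)=5$. It has rank at most $4$ and its Harder--Narasimhan slopes lie in $[3/7,1/2]$. Hence it is semistable of slope $1/2$. It cannot have rank $2$, by the remark above and Lemma \ref{Bb}. So it has finite colength $c$ in $K_1$, and $\chi(E,I)=5-7c$.

Assume $c>0$ and apply Lemma \ref{bn} to $T=E$ and $G=I$. The factors $G_i$ satisfy
\[\sum d_E(G_i)=2,\qquad\sum\rk\,G_i=4+49c,\qquad\sum\varepsilon_E(G_i)=31.\]
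If there is one factor, then (\ref{eps}) gives $31\leqslant173/53$, which is false. So there are two factors, each with $d_E=1$. Their ranks are congruent to $2$ modulo $7$, and $\varepsilon_E(G_i)\leqslant80/\rk\,G_i$. They cannot both have rank at least $9$. So the first factor $G_1\subset\wt{I}$ has rank $2$ and slope $1/2$, and $G_2$ has rank at least $51$.

The map $G_1\to I$ is nonzero since $\mu(G_1)>\mu(E)$, and is therefore injective. So $G_1$ has finite colength in some $B_b$, and $\varepsilon_E(G_1)\leqslant\varepsilon_E(B_b)=-9$. As $\varepsilon_E(G_2)<2$, the sum is not $31$. Therefore $c=0$.

The sheaf $K_2$ is a second syzygy, so it is locally free. By (\ref{K1}), it is a shift of the image of $\O_p$ under the spherical twists in $B$ and then in $E$. These are autoequivalences \cite{st}, so $K_2$ is simple. Its Mukai vector is $5v(E)-v(K_1)=(31,13,169)$, which is primitive and isotropic. By (d) it is Gieseker stable, and it is stable because $\gcd(31,13)=1$.
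\end{proof}

\begin{lemma}\label{step2}
We have $\hom(A,K_2)=8$ and $\Ext^1(A,K_2)=0$, and the evaluation map $A\otimes\Hom(A,K_2)\to K_2$ is surjective.
\end{lemma}
\begin{proof}
We have $d_A(K_2)=3$, $\chi(A,K_2)=8$ and $\Ext^2(A,K_2)=0$. So $n=\hom(A,K_2)\geqslant8$. Write the image of the evaluation map as $I=A^{\oplus l}\oplus I'$, as in Lemma \ref{subquot}(i). Then
\[5\hom(A,I')-\rk\,I'=5n-\rk\,I\geqslant9,\]
and in particular $I'\neq0$. Apply Lemma \ref{bn} to $T=A$ and $G=I'$. Let $r_i,d_i,\varepsilon_i$ be the values of $\rk,d_A,\varepsilon_A$ on the factors. Since $K_2$ is stable, $0<d_i/r_i\leqslant3/31$ and $d_A(I')\leqslant3$. By (\ref{eps}),
\[\varepsilon_i\leqslant\frac{31d_i^2+25}{r_i}\leqslant3d_i+\frac{75}{31d_i}<3d_i+3.\]
From the definitions, $d_i\equiv-2r_i$ and $\varepsilon_i\equiv-r_i$ modulo $5$, so $\varepsilon_i\equiv3d_i$. Hence $\varepsilon_i\leqslant3d_i$, and
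\[9\leqslant5n-\rk\,I=\sum\varepsilon_i\leqslant3d_A(I')\leqslant9.\]
All these inequalities are equalities. Thus $n=8$, which gives $\Ext^1(A,K_2)=0$. Also $d_A(I')=3$, so $I=I'$ has rank $31$ and finite colength $c$ in $K_2$.

Finally, $\varepsilon_i=3d_i$ for all $i$, so $r_i\leqslant(31d_i^2+25)/(3d_i)$. For $d_i=1,2,3$ this gives $r_i\leqslant18,24,33$, and hence $\sum r_i\leqslant54$. On the other hand, $\chi(A,I)=8-5c$, so $j=5c$ and $\sum r_i=31+25c$. Therefore $c=0$.
\end{proof}

\begin{prop}\label{res}
For every $p\in S$ there is an exact sequence
\begin{equation}\label{resp}
A^{\oplus8}\to E^{\oplus5}\to B^{\oplus2}\to\O_p\to0
\end{equation}
which remains exact after applying $\Hom(T,-)$ for $T=A,E,B$.
\end{prop}
\begin{proof}
The sequence is obtained by splicing the three evaluation maps. For $T=B$ and $T=E$, the claim follows from the construction, from (\ref{K1}) and from the vanishing of maps to bundles of smaller slope. For $T=A$, it follows from $\Ext^1(A,K_1)=\Ext^1(A,K_2)=0$ and the construction of the first map.
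\end{proof}

\section{The Surface as a Moduli Space of Kronecker Modules}\label{moduli}
We keep the notation of section \ref{bundles}. In particular, $N=N(S)$.

\begin{prop}\label{component}
The morphism $\iota:S\to Z(N)$ is an isomorphism onto a connected component.
\end{prop}
\begin{proof}
Let $P=A\oplus E\oplus B$ and $\Lambda=\End(P)$. For $q\in S$ consider the right $\Lambda$-module $M_q=\Hom(P,\O_q)$. Applying $\Hom(P,-)$ to (\ref{resp}) gives the first three terms of a projective resolution of $M_p$. For $T=A,E,B$ we have $\Hom_\Lambda(\Hom(P,T),M_q)=\Hom(T,\O_q)$, and also $\Ext^i(T,\O_q)=0$ for $i>0$. Hence
\begin{equation}\label{extiso}
\Ext^i_\Lambda(M_p,M_q)\cong\Ext^i_S(\O_p,\O_q),\qquad i=0,1.
\end{equation}

Next we attach $\Lambda$-modules to the points of $Z(N)$. Let $R$ be $\C$ or $\C[\epsilon]/\epsilon^2$, and let $m_R:V\otimes B_R\to Q_R$ be an $R$-point of $Z(N)$. Put $E_R=\ker m_R$ and $A_R=Q_R^*\otimes\det B_R$. Each $x\in V^*$ gives a map $E_R\to B_R$, and each $\psi\in V$ gives a map $\psi^\dagger:A_R\to B_R$. Each $t\in N\subset V\otimes V$ gives a map $A_R\to V\otimes B_R$, which lands in $E_R$ by the equations of $Z(N)$.

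These maps compose as in Proposition \ref{seq}. So $A_R^*\oplus E_R^*\oplus B_R^*$ is a right $\Lambda\otimes R$-module, free over $R$. For the point $\iota(q)$ this module is $M_q$. The module determines the inclusion $E_R\subset V\otimes B_R$, and hence the $R$-point.

If $\iota(p)=\iota(q)$, then $M_p\cong M_q$, and $p=q$ by (\ref{extiso}). So $\iota$ is injective. Taking $R=\C[\epsilon]/\epsilon^2$, we obtain an injective linear map
\[T_{\iota(p)}Z(N)\to\Ext^1_\Lambda(M_p,M_p)\cong\C^2.\]
Since $\iota(S)$ is a closed surface, $Z(N)$ is smooth of dimension $2$ along $\iota(S)$, and $\iota(S)$ is a connected component. A bijective morphism of smooth complex varieties is an isomorphism.
\end{proof}

\begin{prop}\label{boundary}
Every degenerate module in $Z(N)$ lies in $\iota(S)$. If $m_p$ is degenerate, then $\O_p$ is the cokernel of some $x:E\to B$ with $\dim Nx=2$.
\end{prop}
\begin{proof}
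We first show that every row of a module in $Z(N)$ spans a subspace of dimension at least $4$. If not, by stability we may assume that the matrix is
\[\begin{pmatrix}x_1&x_2&*&*&*\\0&0&y_1&y_2&y_3\end{pmatrix}\]
with $x_1,x_2$ independent and $y_1,y_2,y_3$ independent. By (\ref{eqs}), $t(x_i,y_j)=0$ for all $t\in N$. So $\dim N\langle x_1,x_2\rangle\leqslant3$, contradicting Lemma \ref{NX}(ii).

For $0\neq x\in V^*$, let $L_x\subset Z(N)$ be the set of modules which have, in suitable bases, a matrix
\[\begin{pmatrix}x&a_1&a_2&a_3&a_4\\0&y_1&y_2&y_3&y_4\end{pmatrix}.\]
Every degenerate module lies in some $L_x$. Suppose $L_x\neq\emptyset$. The $y_j$ are independent by the first paragraph, and they vanish on $Nx$ by (\ref{eqs}). By Lemma \ref{NX}(i), $\dim Nx=2$ and the $y_j$ form a basis of $(Nx)^\perp$. After column operations, we may take this to be a fixed basis. The remaining equations are
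\[t(a_i,y_j)=t(a_j,y_i),\qquad t\in N,\]
and they are linear in $(a_1,\dots,a_4)$. So $L_x$ is the image of an open subset of a vector space. In particular, it is connected.

A module $m_p$ lies in $L_x$ if and only if $x\otimes\beta\in V^*\otimes B_p^*$ vanishes on $E_p$ for some $\beta\neq0$. This means that $x:E\to B$ is not surjective at $p$. By Lemma \ref{NX}(i), there is exactly one such $p$, and the cokernel of $x$ is $\O_p$. Hence $L_x$ meets $\iota(S)$, and $L_x\subset\iota(S)$ by Proposition \ref{component}.
\end{proof}

\begin{thm}\label{model}
Let $S$ be a K3 surface with $\mathrm{Pic}(S)=\mathbb{Z}H$ and $H^2=62$. Then $\iota:S\to Z(N(S))$ is an isomorphism of schemes, and $\iota^*\L\cong\O_S(H)$.
\end{thm}
\begin{proof}
By Propositions \ref{component} and \ref{boundary}, the complement of $\iota(S)$ in $Z(N)$ is projective and is contained in $\K^\circ$. By Lemma \ref{affine} it is finite. Since all components of $Z(N)$ have dimension at least $2$, it is empty.
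\end{proof}

\section{Families of K3 Surfaces of Genus 32}\label{families}
Fix $V$, and put $\mathbb{G}=\Gr(3,\Sym^2V)$ and $\Gamma=\PGL(V)$. Let $\Z\subset\mathbb{G}\times\K$ be the family of the schemes $Z(N)$. It is the zero scheme of a section of a bundle of rank $30$. Hence the projective morphism $\Z\to\mathbb{G}$ is smooth over a neighborhood of any net for which $Z(N)$ is a smooth surface.

Let $U\subset\mathbb{G}$ be the set of nets with the following properties:
\begin{enumerate}
\item $Z(N)$ is a K3 surface, and $\L$ restricts to an ample class of degree $62$;
\item $\B$ and $\Q$ restrict to Gieseker stable bundles with Euler characteristics $18$ and $61$;
\item the map $V\to\Hom(\B|_{Z(N)},\Q|_{Z(N)})$ is injective.
\end{enumerate}
These conditions are open and $\Gamma$-invariant. By Theorem \ref{model}, $U$ contains $N(S)$ for every $S$ of Picard rank one and every identification of $\Hom(B,Q)$ with $V$. The polarization in (1) is primitive, as $62$ is square-free. So we obtain a $\Gamma$-invariant morphism $\pi:U\to\F_{32}$.

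\subsection{The Birational Map}
\begin{lemma}\label{fibers}
If $S\in\F_{32}$ has Picard rank one, then $\pi^{-1}(S)$ is a single $\Gamma$-orbit with trivial stabilizer.
\end{lemma}
\begin{proof}
The fiber is nonempty by Theorem \ref{model}. Let $N\in\pi^{-1}(S)$. By (2) and (b), the restrictions of $\B$ and $\Q$ to $Z(N)\cong S$ are $B$ and $Q$. By (3) and Lemma \ref{homs}, $V\cong\Hom(B,Q)$. Under this identification $N\subset N(S)$ by the equations of $Z(N)$, so $N=N(S)$. Hence the fiber is one orbit.

Let $\gamma\in\mathrm{GL}(V)$ preserve $N$. It acts trivially on $Z(N)\cong S$, because $\mathrm{Aut}(S)=1$ \cite[Corollary 15.2.12]{huy}. So the families $m$ and $m\circ(\gamma\otimes1)$ are isomorphic up to a twist by a line bundle, which must be trivial. As $B$ and $Q$ are simple, $\gamma$ is a scalar.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i), (ii)]
A very general point of $\F_{32}$ has Picard rank one. By Lemma \ref{fibers}, the induced map $\mathbb{G}/\Gamma\dashrightarrow\F_{32}$ is dominant and has degree one, so it is birational. A general K3 surface of genus $5$ is an intersection of three quadrics in $\p(V^*)$, so $\mathbb{G}/\Gamma$ is also birational to $\F_5$.

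In view of Theorem \ref{model}, it remains to see that $Z(N)$ meets $\K^\circ$ for general $N$. Since $\Z$ is smooth over $U$, this is an open condition on $N\in U$. Take $N$ very general. Then $N=N(S)$ for a surface $S$ of Picard rank one. The points $[x]\in\p(V^*)$ with $\dim Nx\leqslant2$ are the vertices of the singular quadrics in $N$, and they form a curve. By Proposition \ref{boundary}, the degenerate modules in $Z(N)$ form a subset of dimension at most one.
\end{proof}

\subsection{Stable Rationality}
Let $W=\End(V)^{\oplus2}$, with $\Gamma$ acting by conjugation. This action is generically free. The field $\C(W)^\Gamma$ is the center of the generic division algebra $D$ of degree $6$, and it is stably rational. This follows from the known rationality in degrees $2$ and $3$ \cite{for} and the reduction to coprime factors of the degree \cite{sch}; see also \cite{blb}.

\begin{proof}[Proof of Theorem \ref{main}(iii)]
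By Lemma \ref{fibers}, $\Gamma$ acts generically freely on $\mathbb{G}$. By the no-name lemma \cite{bk}, the quotient $(\mathbb{G}\times W)/\Gamma$ is birational to $\mathbb{G}/\Gamma\times\mathbb{A}^{72}$.

The generic fiber of $(\mathbb{G}\times W)/\Gamma\dashrightarrow W/\Gamma$ is the variety of right ideals of reduced dimension $3$ in a twisted form $D'$ of $\End(\Sym^2V)$. The algebra $D'$ has degree $21$ and is Brauer equivalent to $D^{\otimes2}$. Its index divides both $21$ and $6$, so it divides $3$. Hence the fiber has a rational point \cite[Proposition 1.17]{boi}. It is then a Grassmannian over a division algebra and contains an affine space as an open cell. So $\mathbb{G}/\Gamma$ is stably birational to $W/\Gamma$, and the result follows from (ii).
\end{proof}

\subsection{The Universal Surface}
\begin{proof}[Proof of Theorem \ref{main}(iv)]
The restriction $\Z_U$ of $\Z$ to $U$ is irreducible. By Lemma \ref{fibers}, the natural map $\Z_U/\Gamma\dashrightarrow\F_{32,1}$ is birational.

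Let $\Z^\circ\subset\Z$ be the preimage of $\K^\circ$. The fiber of $\Z^\circ\to\K^\circ$ over a quintic $C$ is the Grassmannian of $3$-dimensional subspaces of the annihilator of the quadrics containing $C$. This annihilator is $H^0(C,\O_C(2))^*$, the irreducible representation $R_{10}$ of $\mathrm{SL}_2$ of dimension $11$. By Lemma \ref{affine},
\[\Z^\circ\cong\Gamma\times^{\PGL_2}\Gr(3,R_{10}).\]
This variety is irreducible, and it meets $\Z_U$ by part (i). Hence $\F_{32,1}$ is birational to $\Gr(3,R_{10})/\PGL_2$, which is rational by Proposition \ref{decics}.
\end{proof}

\begin{rem}
Decker and Popescu used a computer to construct a smooth threefold of degree $18$ in $\p^5$ with $\chi(\O)=2$ and negative Kodaira dimension \cite[Example 1.6]{dp}. They start from a general module with Hilbert function $(1,6,3)$, that is, from a net, and they ask for a geometric construction. We expect their threefold to be the closure of the union of the quintics apolar to the net. This is neither proved nor used here.
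\end{rem}

\appendix
\section{Nets of Binary Forms of Degree Ten}
We apply the double bundle method of Bogomolov and Katsylo \cite{bk}. Write $R=R_{10}$ as the space of polynomials in $z$ of degree at most $10$. The Lie algebra $\g$ of $\PGL_2$ has a basis acting by
\[e(z^i)=iz^{i-1},\qquad h(z^i)=(i-5)z^i,\qquad f(z^i)=(10-i)z^{i+1}.\]
For $N\in\Gr(3,R)$ consider the map from a space of dimension $12$ to a space of dimension $11$
\[\varphi_N:N\oplus(\g\otimes N)\to R,\qquad(u_0,\xi\otimes u)\mapsto u_0+\xi u.\]

\begin{lemma}\label{kernel}
For general $N$, the map $\varphi_N$ is surjective, and its kernel is spanned by a pair $(u_0,\tau)$ in which $\tau\in\g\otimes N$ has rank $3$.
\end{lemma}
\begin{proof}
The condition is open, so one example suffices. Let $N$ be spanned by
\[u_1=z+z^4,\qquad u_2=z^2+z^8,\qquad u_3=z^6+z^9.\]
Then $N+hN=\langle z,z^2,z^4,z^6,z^8,z^9\rangle$. Modulo this subspace,
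\[eu_1\equiv1+4z^3,\quad fu_2\equiv8z^3,\quad eu_3\equiv6z^5,\quad eu_2\equiv8z^7,\quad fu_3\equiv4z^7+z^{10}.\]
So $\varphi_N$ is surjective. Its kernel is given by the relation $eu_3-fu_1-3hu_2=0$.
\end{proof}

\begin{prop}\label{decics}
The quotient $\Gr(3,R)/\PGL_2$ is rational.
\end{prop}
\begin{proof}
For $c\in\g^*$ define $\theta_c:\g\otimes R\to R$ by $\theta_c(\xi\otimes u)=\xi u+c(\xi)u$. A nonzero linear form vanishing on the image would span a subrepresentation of $R^*$. So $\theta_c$ is surjective, and the kernels form an equivariant vector bundle $\mathcal{V}$ of rank $22$ on $\g^*$.

For $N$ as in Lemma \ref{kernel}, there is a unique $c\in\g^*$ with $u_0=(c\otimes1)\tau$, and then $\theta_c(\tau)=0$. The tensor $\tau$ determines $N$. So $N\mapsto(c,[\tau])$ is an equivariant, generically injective map $\Gr(3,R)\dashrightarrow\p(\mathcal{V})$. Both varieties are irreducible of dimension $24$, so it is birational.

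Let $T\subset\PGL_2$ be a maximal torus, with normalizer $T\rtimes\langle w\rangle$, where $w^2=1$. A general orbit in $\g^*$ meets the line $\mathfrak{t}^*=(\g^*)^T$ in a pair of points $\pm c$. Hence
\[\C(\p(\mathcal{V}))^{\PGL_2}=\C(\p(\mathcal{V}|_{\mathfrak{t}^*}))^{T\rtimes\langle w\rangle}.\]
Put $L=\C(\mathfrak{t}^*)=\C(c)$ and $L_0=L^w=\C(c^2)$. The generic fiber $\mathcal{V}_L$ is a sum of weight spaces for $T$, and $w$ acts semilinearly on it, exchanging opposite weights.

Choose bases of the positive weight spaces and take their images under $w$. By Hilbert's Theorem 90, choose also a $w$-invariant basis of the zero weight space. This gives a basis of weight vectors which is permuted by $w$. In the dual coordinates, the $T$-invariant rational functions on $\p(\mathcal{V}_L)$ are generated over $L$ by a $w$-stable lattice of Laurent monomials.

The field of invariants is therefore the function field of a torus over $L_0$ which is split by the quadratic extension $L/L_0$. Such a torus is a product of copies of $\mathbb{G}_m$, of $R_{L/L_0}\mathbb{G}_m$ and of the norm one torus. All three are rational over $L_0$, and $L_0$ is rational over $\C$.
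\end{proof}

\end{document}
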